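\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{^{\sf T}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\epf}{\hfill$\Box$\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Runaway Solutions and the Initial Value Problem for the
Relativistic Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

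\begin{abstract}
\noindent We consider the equations of Eckart and of Landau and Lifshitz for a
viscous, heat conducting fluid in Minkowski space. They have runaway solutions
and are commonly held to admit no initial value formulation. We prove that the
unmodified nonlinear equations do admit one. A solution whose gradients stay
small for all future times is determined by its initial velocity, temperature,
and chemical potential. Such solutions form a repulsive invariant graph in the
space of Cauchy data. For all data close to any equilibrium, moving or at rest,
there is a solution on this graph, and it returns to equilibrium. For large
data and small dissipation, solutions exist as long as the Euler flow is smooth
and converge to it. The influence of data outside the light cone is
exponentially small.
\end{abstract}


\section{Introduction}

The relativistic Navier--Stokes equations were written down by Eckart \cite{E}
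in 1940 and, in a second version, by Landau and Lifshitz \cite{LL}. They
entered the textbooks, but were later given up as evolution equations, because
no way was found to determine their solutions from initial data. Our aim is to
provide such a way. It is suggested by the treatment of radiation reaction by
Kunze and Spohn \cite{KS}.

Let us begin with the equations. The metric is $g={\rm diag}(-1,1,1,1)$. Greek
indices run from $0$ to $3$ and Latin ones from $1$ to $3$, and
$\p=(\p_t,\nabla)$. The fluid has four-velocity $u$, temperature $\theta>0$,
and chemical potential $\theta\alpha$. The pressure $p(\theta,\alpha)$ is a
smooth function on an open set. It defines the enthalpy density $h$ and the
particle density $n$ through
\begin{equation}\label{gibbs}
   dp=(h/\theta)\,d\theta+n\theta\,d\alpha .
\end{equation}
The viscosities $\eta,\zeta$ and the heat conductivity $\chi$ are smooth
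functions of $(\theta,\alpha)$. With $p''$ the Hessian of $p$ in the variables
$(\theta,\theta\alpha)$, we assume throughout that
$$ h,n,\eta,\chi>0,\qquad \zeta>0\ \mbox{ or }\ \zeta\equiv 0,\qquad
   p''>h^{-1}\,dp\otimes dp. \eqno{(C)} $$
The last condition expresses thermodynamic stability and a subluminal speed of
sound. The equations of motion are
\begin{equation}\label{cons}
   \p_\mu(hu^\mu u^\nu+pg^{\mu\nu}+\eps\tau^{\mu\nu})=0,\qquad
   \p_\mu(nu^\mu+\eps j^\mu)=0,
\end{equation}
where $\eps>0$ is the ratio of the microscopic to the macroscopic length. Put
$\Delta^{\mu\nu}=g^{\mu\nu}+u^\mu u^\nu$ and
\[ \pi^{\mu\nu}=-\eta\,\Delta^{\mu\mu'}\Delta^{\nu\nu'}
   (\p_{\mu'}u_{\nu'}+\p_{\nu'}u_{\mu'})
   -(\zeta-\tfrac23\eta)\,\Delta^{\mu\nu}\p_\sigma u^\sigma . \]
Eckart's choice is
\begin{equation}\label{eck}
   \tau^{\mu\nu}=\pi^{\mu\nu}+q^\mu u^\nu+u^\mu q^\nu,\quad
   q^\mu=-\chi\Delta^{\mu\nu}(\p_\nu\theta+\theta u^\sigma\p_\sigma u_\nu),
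   \quad j^\mu=0,
\end{equation}
and that of Landau and Lifshitz is
\begin{equation}\label{lan}
   \tau^{\mu\nu}=\pi^{\mu\nu},\qquad
   j^\mu=-\chi\,(n\theta/h)^2\,\Delta^{\mu\nu}\p_\nu\alpha .
\end{equation}
As unknown we take $\psi=(\beta_\nu,\alpha)$ with $\beta_\nu=u_\nu/\theta$. It
ranges over an open set $\cO\subset\R^5$. In both cases (\ref{cons}) becomes
\begin{equation}\label{NS}
   F_\eps(\psi):=A^\mu(\psi)\p_\mu\psi
   -\eps\,\p_\mu\big(B^{\mu\nu}(\psi)\p_\nu\psi\big)=0
\end{equation}
with smooth $5\times5$ matrices. For $\eps=0$ these are the Euler equations.

In contrast to the Newtonian case, (\ref{NS}) contains second time derivatives.
For instance, Eckart's equations linearized at rest give, for a spatially
constant velocity $v$,
\begin{equation}\label{toy}
   h\dot v=\eps\chi\theta\,\ddot v .
\end{equation}
This is the Abraham--Lorentz equation of a free charge, with its runaway
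solutions. After the early work of Pichon \cite{P}, Hiscock and Lindblom
\cite{HL} showed that growing modes occur in both theories, for (\ref{lan}) as
soon as the fluid moves. The growth rate is unbounded in the wave number, so
that the Cauchy problem with data $(\psi,\p_t\psi)$ is ill-posed \cite{KL}. One
might try to pose data on a hypersurface orthogonal to $u$, but there is none
if the flow has vorticity. Kost\"adt and Liu \cite[Sect.~V]{KL} left open
whether an initial value formulation exists in that situation, even for the
scalar diffusion equation. Geroch \cite{G2} concluded that one has to live with
two theories: the Navier--Stokes system for the physics, and a hyperbolic
substitute for the mathematics.

Accordingly, the existence theory has been developed for modified equations,
such as those of \cite{IS,FT,BDN,K}; see the review \cite{D}. For (\ref{NS})
itself the closest positive results known to us concern the linear diffusion
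equation with constant coefficients in one space dimension. Kost\"adt and Liu
pointed out that a condition at infinity might replace the second Cauchy datum.
Recently Gavassino \cite{Ga} obtained a well-posed problem by keeping only the
stable branch of the dispersion relation, for band-limited data. We know of no
such result for the nonlinear equations, or for a flow with vorticity.

For the Lorentz--Dirac equation the analogous difficulty is well understood.
Dirac \cite{Di} replaced the initial acceleration by a condition at $t=\infty$.
Kunze and Spohn \cite{KS}, working with a scalar field, exploited that the
highest derivative carries a small factor. The physical solutions then fill a
repulsive center manifold, which is a graph over the Newtonian data. An a
priori bound for all times selects this manifold, and the motion on it is
controlled by the energy corrected by a Schott term.

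We apply this idea to (\ref{NS}). The a priori bound will be the smallness of
$\eps\p\psi$ and $\eps^2\p^2\psi$, which is assumed anyway when (\ref{NS}) is
derived. Geometric singular perturbation theory, used in \cite{KS}, is not
available here. The equation generates no flow, and the rank of $B^{00}$, hence
the number of runaway modes, changes where the three-velocity vanishes. Instead
we view (\ref{NS}) as a degenerate elliptic system in the half space $t>0$,
with $\psi(0)$ as Dirichlet datum. For linear scalar equations this is the
setting of Fichera, Oleinik \cite{OR}, and Kohn and Nirenberg \cite{KN}, from
whom we take the method of elliptic regularization. Two further points are
needed. The first is an algebraic property of (\ref{eck}) and (\ref{lan}) which
prevents a loss of derivatives under linearization. The second is an estimate
for high derivatives up to the plane $t=0$, which holds regardless of where
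this plane is characteristic.


\section{Main results}\label{main}

All results hold for both (\ref{eck}) and (\ref{lan}). Let $\cK\subset\cO$ be
compact and $\eps\le T\le\infty$. We call $\psi\in C^2([0,T]\times\R^3)$
{\em $\kappa$-slow} if it takes values in $\cK$ and
\begin{equation}\label{slow}
   \eps|\p\psi|+\eps^2|\p^2\psi|\le\kappa .
\end{equation}
For $T=\infty$ the time interval is $[0,\infty[$. Neither decay at infinity nor
closeness to a constant is required.

\begin{theorem}\label{uni}
There are $\kappa_0,\lambda,C>0$, depending only on $\cK$, with the following
property. If $\psi,\tilde\psi$ are $\kappa_0$-slow solutions of (\ref{NS}) on
$[0,T]\times\R^3$ and $z=\tilde\psi-\psi$, then for all $(t,x)$ and $R\ge0$
\begin{equation}\label{cone}
   |z(t,x)|^6\le C\Big(e^{\lambda t/\eps}\sup_{|y-x|\le t+R}|z(0,y)|
   +e^{-\lambda R/\eps}+e^{-\lambda(T-t)/\eps}\Big).
\end{equation}
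In particular, if $T=\infty$ and $\psi(0)=\tilde\psi(0)$, then
$\psi=\tilde\psi$.
\end{theorem}

Let $\cI_\eps$ be the set of Cauchy data $(\psi(0),\p_t\psi(0))$ of the
$\kappa_0$-slow solutions with $T=\infty$. It takes the place of the center
manifold. It is forward invariant by definition, and by Theorem \ref{uni} it is
a graph over the Newtonian data $\psi(0)$. It is also repulsive: any other
solution with the same $\psi(0)$ ceases to be slow in finite time, and
(\ref{cone}) bounds this time. Our principal result says that the graph covers
a full neighborhood of every equilibrium.

For a multi-index $I=(I_0,\ldots,I_3)$ we define the weight
$[I]=2I_0+I_1+I_2+I_3$. Let $s\ge10$ be an even integer,
$\Omega=\,]0,\infty[\,\times\R^3$, $\|\cdot\|$ the norm of $L^2(\Omega)$, and
\[ \tn{\phi}^2=\sum_{[I]\le s-1}\|\p\p^I\phi\|^2,\qquad
   \|f\|_s^2=\sum_{[I]\le s}\|\p^If\|^2 . \]
We write $H^\infty=\bigcap_m H^m$, and $C^m_b$ for functions with bounded
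continuous derivatives up to order $m$.

\begin{theorem}\label{glob}
Let $\bar\psi\in\cO$ and $\eps>0$. If $\|\psi_0-\bar\psi\|_{H^{s+4}(\R^3)}$ is
sufficiently small, then (\ref{NS}) has a solution $\psi\in C^2(\bar\Omega)$
with $\psi(0)=\psi_0$ and
\begin{equation}\label{globest}
   \sup_{t\ge0}\|\psi(t)-\bar\psi\|_{H^{s-1}}
   +\|\psi-\bar\psi\|_{C_b^2(\bar\Omega)}+\tn{\psi}
   \le C\|\psi_0-\bar\psi\|_{H^{s+4}} .
\end{equation}
As $t\to\infty$, the function $\psi-\bar\psi$ and its first and second
derivatives tend to zero uniformly in $x$.
\end{theorem}

If $\cK$ is a neighborhood of $\bar\psi$ and the data are small enough, this
solution is $\kappa_0$-slow. It is then the only global slow solution with
these data.

Next we turn to large data. The Euler equations are symmetric hyperbolic, so
they have a smooth solution on some time interval for all data in
$\bar\psi+H^\infty(\R^3)$ with values in a compact subset of $\cO$. Put
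$\Omega_T=\,]0,T[\,\times\R^3$.

\begin{theorem}\label{large}
Let $T<\infty$ and let $\psi^0\in\bar\psi+H^\infty(\Omega_T)$ be a solution of
$F_0(\psi^0)=0$ with values in a compact subset of $\cO$. For every $m\ge5$
there are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ equation (\ref{NS}) has
a solution $\psi^\eps$ on $\Omega_T$ with
\[ \psi^\eps(0)=\psi^0(0),\qquad
   \|\psi^\eps-\psi^0\|_{H^m(\Omega_T)}\le C\eps . \]
\end{theorem}

\begin{remarks}{\rm
(i) The solution $\psi^\eps$ is $C\eps$-slow. By (\ref{cone}) it is unique
among slow solutions up to an error $Ce^{-\lambda(T-t)/6\eps}$. As (\ref{toy})
indicates, no more can be expected on a finite time interval.
\medskip

\noindent
(ii) There is no conflict with \cite{HL}, since the growing modes violate
(\ref{slow}). Nor do we claim strict causality. According to (\ref{cone}), the
influence of data outside the backward light cone decays exponentially on the
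microscopic scale $\eps$. This corresponds to Dirac's preacceleration.
\medskip

\noindent
(iii) The velocity of $\bar\psi$ is arbitrary. By Lorentz invariance the data
may therefore be given on any spacelike hyperplane.
\medskip

\noindent
(iv) We have not optimized the number of derivatives, and we do not prove that
the graph $\cI_\eps$ is differentiable. The coupling to gravity is not
considered.}
\end{remarks}

Geroch \cite{G1} and Lindblom \cite{L} argued that the solutions of hyperbolic
fluid theories satisfy the Navier--Stokes equations up to a small remainder.
Whenever this is so, they are close to an exact solution.

\begin{theorem}\label{comp}
Let $\psi^\eps$ be as in Theorem \ref{large}. Let $\tilde\psi^\eps$ be any
functions with values in a fixed compact subset of $\cO$ such that
$\tilde\psi^\eps(0)=\psi^\eps(0)$ and $\tilde\psi^\eps-\bar\psi$ is bounded in
$C_b^2(\bar\Omega_T)\cap H^2(\Omega_T)$. Then for every $T'<T$ there are
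$c,C>0$ such that, for small $\eps$,
\[ \|\tilde\psi^\eps-\psi^\eps\|_{L^2(\Omega_{T'})}\le
   C\big(\|F_\eps(\tilde\psi^\eps)\|_{L^2(\Omega_T)}+e^{-c/\eps}\big). \]
\end{theorem}

In Section \ref{alg} we collect the algebraic facts about $A$ and $B$. They
lead in Section \ref{lya} to a local Lyapunov inequality and to Theorem
\ref{uni}. The solutions of Theorems \ref{glob} and \ref{large} are constructed
in Section \ref{exist}, and Theorem \ref{comp} is proved in Section
\ref{compsect}. The construction rests on an a priori bound, Lemma
\ref{apriori}, whose longer proof is deferred to an appendix, Section
\ref{app}.


\section{Structure of the dissipative terms}\label{alg}

In this section we compute at a fixed state $\psi$. Tensors are differentiated
with respect to $\psi$ in Cartesian components. Afterwards all components are
referred to an orthonormal frame with time axis $u$, chosen smoothly in $u$.
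For a covector $\xi$ we write $A(\xi)=\xi_\mu A^\mu$, and similarly for other
matrices. Let $b_\nu$ be the frame components of $d\beta$. Then
\[ b_0=\theta^{-2}d\theta,\qquad b_i=\theta^{-1}du_i, \]
and $b_0,\ldots,b_3,d\alpha$ is a basis of the linear forms on $\R^5$.

The ideal fluxes in (\ref{cons}) are the $\psi$-gradient of $pu^\mu/\theta$, as
is well known \cite{RS} and follows from (\ref{gibbs}). Hence $A^\mu$ is
symmetric. With $e=h-p$, the rows of $A(\xi)$ for energy, momentum, and
particle number are
\begin{equation}\label{rows}
   \xi_0\,de+h\xi_i\,du_i,\qquad \xi_0h\,du_i+\xi_i\,dp,\qquad
   \xi_0\,dn+n\xi_i\,du_i .
\end{equation}

Let $w=(w_\nu)\in(\R^5)^4$ stand for a value of $(\p_\nu\psi)$, so that
$(\tau^{\mu\,\cdot},j^\mu)=-B^{\mu\nu}w_\nu$. Put
$\Sigma_{\mu\nu}=\frac12(\p_\mu\beta_\nu+\p_\nu\beta_\mu)$, and let
$\Sigma^\circ_{ik}$ be the trace free part of $\Sigma_{ik}$. Then
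$\pi_{ik}=-2\eta\theta\Sigma^\circ_{ik}-\zeta\theta\Sigma_{ll}\delta_{ik}$ and
$q_i=-2\chi\theta^2\Sigma_{0i}$. Thus the bilinear form
$w'_\mu\cdot B^{\mu\nu}w_\nu$ is symmetric, and
\[ w_\mu\cdot B^{\mu\nu}w_\nu=2\eta\theta\,|\Sigma^\circ|^2
   +\zeta\theta\,(\Sigma_{ll})^2+
   \begin{cases}4\chi\theta^2\,\Sigma_{0i}\Sigma_{0i}&\mbox{for (\ref{eck})},\\
   \chi(n\theta/h)^2\,\p_i\alpha\,\p_i\alpha&\mbox{for (\ref{lan})}.
   \end{cases} \]
Consequently
\[ B^{\mu\nu}=(L^\mu)\tr L^\nu \]
with smooth matrices $L^\mu(\psi)$. Up to positive factors, the rows of the map
$w\mapsto L^\mu w_\mu$ are five independent components of $\Sigma^\circ$, the
trace $\Sigma_{ll}$ if $\zeta>0$, and either $\Sigma_{0i}$ or $\p_i\alpha$. The
rows of $L(\xi)$ are obtained by substituting
$\Sigma_{\mu\nu}=\frac12(\xi_\mu b_\nu+\xi_\nu b_\mu)$ and
$\p_i\alpha=\xi_i\,d\alpha$.

\begin{lemma}\label{pos}
(i) If $\xi\ne0$ and $\xi_0\ge(\xi_i\xi_i)^{1/2}$, then $A(\xi)$ is positive
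definite.

\noindent
(ii) If $\xi\ne0$, $A(\xi)z=0$, and $L(\xi)z=0$, then $z=0$.
\end{lemma}
\pf (i) The condition on $\xi$ does not depend on the frame. From (\ref{rows}),
(\ref{gibbs}), and the identity
$\theta^{-2}d\theta\,de+d\alpha\,dn=\theta^{-1}p''$ we see that the quadratic
form of $\theta A(\xi)$ is
\[ \xi_0\,(p''+h\,du_i\,du_i)+2\,dp\,\xi_i\,du_i . \]
It is positive definite by $(C)$.

(ii) If all $\xi_i$ vanish we use (i). Otherwise $\Sigma^\circ=0$ gives
$b_i(z)=0$, and then the momentum row gives $dp(z)=0$. The last rows of
$L(\xi)$ give $d\theta(z)=0$ or $d\alpha(z)=0$, and by (\ref{gibbs}) both
vanish. \epf

Part (ii) is a space-time form of the condition of Shizuta and Kawashima
\cite{SK}. We now come to the main point. The linearization of (\ref{NS})
contains the first order term $G^\mu(\psi,\eps\p\psi)\p_\mu z$, where
\[ G^\mu(\psi,w)z=-dB^{\mu\nu}[z]\,w_\nu . \]
This term is small, but it is not symmetric, and the dissipation does not
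control all derivatives of $z$. The next lemma removes the difficulty.

\begin{lemma}\label{sym}
For $\psi$ near $\cK$ and $w$ near $0$ there are smooth matrices $S,S',\Gamma$,
equal to $1,1,0$ at $w=0$, such that for all $\mu$
\[ \tilde A^\mu:=S\tr(A^\mu+G^\mu)-\Gamma L^\mu\ \mbox{ is symmetric},
   \qquad L^\mu S=S'L^\mu . \]
\end{lemma}
\pf With a matrix $Q$ we associate the two-form
$(y,z)\mapsto y\cdot Qz-z\cdot Qy$. We write $\equiv$ for equality modulo sums
$\sum_r\gamma_r\wedge\ell_r(\xi)$. Here the $\ell_r(\xi)$ are the rows of
$L(\xi)$, and the $\gamma_r$ are linear forms which are independent of $\xi$,
smooth in $(\psi,w)$, and zero at $w=0$. For the symmetry it suffices to show
that the two-form of $S\tr(A+G)(\xi)$ is $\equiv0$, since the $\gamma_r$ can
then be taken as the columns of $\Gamma$.

The two-form of $G(\xi)$ is
\begin{equation}\label{two}
   \xi_\mu\,(b_\nu\wedge d\tau^{\mu\nu}+d\alpha\wedge dj^\mu),
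\end{equation}
with differentials taken at fixed $w$. For all $\psi$ the pair $(\tau,j)$ lies
in the range $\cR(\psi)$ of the transpose of $w\mapsto L^\mu w_\mu$. This
transpose is injective. Therefore any part of $(d\tau,dj)$ with values in
$\cR$, smooth and linear in $w$, contributes $\equiv0$ to (\ref{two}). The
remaining part is found by differentiating the equations for $\cR$. In both
theories they include the symmetry of $\tau$ and, if $\zeta\equiv0$, the
condition $g_{\mu\nu}\tau^{\mu\nu}=0$.

For (\ref{eck}) the other equations are $\tau^{\mu\nu}u_\mu u_\nu=0$ and $j=0$.
They give $d\tau^{00}=2\theta q_kb_k$. Modulo $\cR$ we may thus replace $d\tau$
by $2\theta q_kb_k\,{\rm diag}(1,\frac13,\frac13,\frac13)$, and (\ref{two}) is
\[ \equiv2\theta q_k\,(\xi_0b_0+\tfrac13\Sigma_{ll})\wedge b_k . \]
This is $\equiv0$ because of the identities
\[ \xi_0\,b_0\wedge b_k=2\,b_0\wedge\Sigma_{0k},\qquad
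   \Sigma_{ll}\wedge b_k=\tfrac65\,b_i\wedge\Sigma^\circ_{ik}. \]
Hence $S=1$ and $S'=1$ will do.

For (\ref{lan}) the other equations are $\tau^{\mu\nu}u_\nu=0$ and
$j^\mu u_\mu=0$. They give $d\tau^{00}=0$, $d\tau^{0i}=\theta\tau_{ik}b_k$, and
$dj^0=\theta j_kb_k$, while the purely spatial components lie in $\cR$. So
(\ref{two}) is
\[ \equiv\theta\tau_{ik}(\xi_0b_i+\xi_ib_0)\wedge b_k
   +\theta\xi_0\,d\alpha\wedge j_kb_k
   \equiv\theta\xi_0\,d\alpha\wedge j_kb_k . \]
Indeed $\tau_{ik}\,b_i\wedge b_k=0$, and $\tau_{ik}\xi_ib_k=\tau_{ik}\Sigma_{ik}$
is a combination of rows of $L(\xi)$. Now put $Sz=z+d\alpha(z)\,v$, where
$v\in\R^5$ has $b_0(v)=d\alpha(v)=0$ and $b_i(v)=v_i$. By (\ref{rows}), the
factor $S\tr$ adds to the two-form the term
\[ d\alpha\wedge v_i\big[\theta\xi_0(h\delta_{ik}+\tau_{ik})b_k
   +\xi_i\,dp+\xi_k\,d\tau^{ki}\big]. \]
We define $v$ by $(h\delta_{ik}+\tau_{ik})v_i=-j_k$, which is possible for
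small $w$. Then the terms with $\xi_0$ cancel. The others are $\equiv0$, since
$\xi_i\,d\alpha$ is a multiple of a row of $L(\xi)$. Finally, $L(\xi)$ does not
contain $\xi_0$. Hence $L(\xi)(S-1)z=d\alpha(z)L(\xi)v$ is a linear function of
the $\xi_i\,d\alpha(z)$, and this defines $S'$. \epf


\section{The Lyapunov current and uniqueness}\label{lya}

From now on all components are Cartesian. With a view to Section \ref{exist} we
allow for an artificial viscosity $\delta$. For $0<\eps\le1$ and
$0\le\delta\le1$ we define matrices $M^\mu(\psi)$ and $\cB^{\mu\nu}(\psi)$ by
\[ Lz=L^\mu\p_\mu z,\qquad
   Mz=M^\mu\p_\mu z=(\sqrt\eps\,Lz,\sqrt\delta\,\p z),\qquad
   \cB^{\mu\nu}=(M^\mu)\tr M^\nu . \]
Given $C^1$ fields $\psi$ and $w$, we evaluate $G,S,S',\Gamma,\tilde A$ at
$(\psi,\eps w)$ and put
\begin{align*}
   \cL z&=(A^\mu+G^\mu)\p_\mu z-\p_\mu(\cB^{\mu\nu}\p_\nu z),\\
   \cJ^\mu(z)&=\tfrac12\,z\cdot\tilde A^\mu z-Sz\cdot\cB^{\mu\nu}\p_\nu z .
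\end{align*}
The second term of $\cJ^0$ plays the role of the Schott term in
\cite[Lemma 4.2]{KS}. It makes $\cJ^0$ indefinite, in accordance with the
observation of \cite{GAH} that the entropy of these theories has no maximum.
With $S''={\rm diag}(S',S,S,S,S)$ we have
\begin{equation}\label{MS}
   M^\mu S=S''M^\mu .
\end{equation}

\begin{lemma}\label{current}
Let $\psi$ take values in $\cK$ and let $\varrho=|\p\psi|+|w|+|\p w|$ be
sufficiently small. Then for all $z\in C^2$, uniformly in $\eps$ and $\delta$,
\begin{equation}\label{gard}
   \p_\mu\cJ^\mu(z)+\tfrac12|Mz|^2\le Sz\cdot\cL z+C\varrho|z|^2,
\end{equation}
\begin{equation}\label{J0}
   \cJ^0(z)\ge c|z|^2-C|Mz|^2\quad\mbox{with } c>0 .
\end{equation}
\end{lemma}
\pf By Lemma \ref{sym},
\[ Sz\cdot\cL z=\p_\mu\cJ^\mu(z)-\tfrac12z\cdot(\p_\mu\tilde A^\mu)z
   +z\cdot\Gamma Lz+M(Sz)\cdot Mz . \]
Here $|\p\tilde A|\le C\varrho$ and
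$|\Gamma Lz|\le C\eps\varrho|Lz|\le C\varrho|Mz|$. By (\ref{MS}) we have
$M(Sz)=S''Mz+O(\varrho|z|)$, and $S''=1+O(\varrho)$. This gives (\ref{gard}).
The bound (\ref{J0}) follows from Lemma \ref{pos}(i). \epf

A similar inequality holds for the difference of two slow fields, even if this
difference is large.

\begin{lemma}\label{diff}
Let $\psi,\tilde\psi$ be $\kappa$-slow with $\kappa$ sufficiently small. Put
$z=\tilde\psi-\psi$ and evaluate $A,L$ at $\psi$. There is a $C^1$ vector field
$J$ such that
\begin{gather*}
   |J^\mu-\tfrac12z\cdot A^\mu z|\le C(\kappa|z|^2+\eps|z||Lz|),\\
   \p_\mu J^\mu+\tfrac\eps4|Lz|^2\le C\kappa\eps^{-1}|z|^2
   +C|z|\,|F_\eps(\tilde\psi)-F_\eps(\psi)| .
\end{gather*}
\end{lemma}
\pf By rescaling space and time we may assume $\eps=1$. We take $\delta=0$ and
$w=\frac12(\p\psi+\p\tilde\psi)$. Write
\[ F_1(\psi)=A^\mu\p_\mu\psi-B^{\mu\nu}\p_\mu\p_\nu\psi
   -dB^{\mu\nu}[\p_\mu\psi]\,\p_\nu\psi . \]
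Smooth functions on $\cO$ are Lipschitz on $\cK$. Hence in $F_1(\tilde\psi)$ we
may evaluate the coefficients at $\psi$, with an error $O(\kappa|z|)$. The
quadratic terms then differ by
$dB^{\mu\nu}[\p_\mu z]w_\nu+dB^{\mu\nu}[w_\mu]\p_\nu z$, and therefore
\begin{align*}
   F_1(\tilde\psi)-F_1(\psi)
   &=\cL z-\tfrac12dB^{\mu\nu}[\p_\mu z]\,\p_\nu z+O(\kappa|z|)\\
   &=\cL z-\p_\mu P^\mu+O(\kappa|z|),
\end{align*}
where $P^\mu=\frac12(B^{\mu\nu}(\tilde\psi)-B^{\mu\nu}(\psi))\p_\nu z
=O(\kappa|z|)$. Let $\tilde L$ be the operator $L$ with coefficients at
$\tilde\psi$. Since $\p z$ and $\p(Sz)$ are $O(\kappa)$, both $(\tilde L-L)z$
and $(\tilde L-L)(Sz)$ are $O(\kappa|z|)$. Also $|L(Sz)|\le C(|Lz|+|z|)$. Thus
\[ 2\,\p_\mu(Sz)\cdot P^\mu=\tilde L(Sz)\cdot\tilde Lz-L(Sz)\cdot Lz
   =O\big(\kappa|z|(|z|+|Lz|)\big). \]
The claim follows from (\ref{gard}) with $J^\mu=\cJ^\mu(z)-Sz\cdot P^\mu$. \epf

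\noindent{\bf Proof of Theorem \ref{uni}\,:} Again let $\eps=1$. By Lemma
\ref{pos}(i) and compactness there is $a>1$ such that $A(1,\xi')$ is uniformly
positive definite on $\cK$ for $|\xi'|\le a$. For such $\xi=(1,\xi')$ and small
$\kappa_0$ we have $\xi_\mu J^\mu\ge c|z|^2-C|Lz|^2$. Fix $(t_0,x_0)$ and let
$W=\exp(-\lambda t-\lambda a|x-x_0|)$. Lemma \ref{diff} gives
\[ \p_\mu(WJ^\mu)+W\big[(c\lambda-C\kappa_0)|z|^2
   +(\tfrac14-C\lambda)|Lz|^2\big]\le0 . \]
We choose first $\lambda$ and then $\kappa_0$ so small that both coefficients
are positive. Since $|J|\le C|z|\le C$, integration yields
\[ \int_{\Omega_T}W|z|^2\le C\int d^3y\,e^{-\lambda a|y-x_0|}\,|z(0,y)|
   +Ce^{-\lambda T}. \]
The region $|y-x_0|>t_0+R$ contributes at most $Ce^{-\lambda(t_0+R)}$, because
$a>1$. On the other hand, $z$ is bounded and uniformly Lipschitz, and $T\ge1$.
Integrating only over a ball around $(t_0,x_0)$ of radius $c|z(t_0,x_0)|$, we
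see that the left side is at least $ce^{-\lambda t_0}|z(t_0,x_0)|^6$. This is
(\ref{cone}). \epf


\section{Construction of the slow solutions}\label{exist}

We look for $\psi$ in the form $\psi^*+\phi$ with a given
$\psi^*\in C_b^\infty(\bar\Omega)$. For $0<\eps,\delta\le1$ consider the
elliptic problem
\begin{equation}\label{reg}
   F_\eps(\psi^*+\phi)-F_\eps(\psi^*)-\delta\sum_\mu\p_\mu^2\phi+D(t)\phi=f
   \ \mbox{ in }\Omega,\qquad\phi(0)=0,
\end{equation}
where $D\in C_b^\infty$ is a scalar damping and $f\in H^\infty(\Omega)$. Let
\[ \rho=\sum_{1\le|K|\le s+2}\big(|\p^K\psi^*|+|\p^KD|\big)
   +\sum_{1\le[K]\le s/2+2}|\p^K\phi| . \]
The two existence theorems correspond to the following two cases.
\begin{itemize}
\item[(I)] $\eps=1$, $D=\delta$, $f=0$ for $t\ge1$, $\sup|\psi-\bar\psi|\le\kappa$,
and $\|\rho\|\le\kappa$.
\item[(II)] $\delta\le D\le2$, and $D(t)\ge1$ for $t\ge T_1$.
\end{itemize}

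\begin{lemma}\label{apriori}
There are $\kappa,\lambda,C>0$, depending only on $\cK$, $s$, and $\bar\psi$,
with the following property. Let $\phi\in H^\infty(\Omega)$ solve (\ref{reg}),
let $\psi^*$ and $\psi=\psi^*+\phi$ take values in $\cK$, and let
$\rho\le\kappa$. Then
\begin{align*}
   \tn{\phi}+\sqrt\delta\,\|\phi\|+\sup_{t\ge0}\|\phi(t)\|_{L^2}
   &\le C\|f\|_s&&\mbox{in case {\rm(I)}},\\
   \tn{\phi}+\|\phi\|&\le Ce^{\lambda T_1}\|f\|_s&&\mbox{in case {\rm(II)}}.
\end{align*}
\end{lemma}

The hypotheses on $\phi$ are themselves controlled by $\tn{\phi}$. Indeed,
Sobolev's inequality in four dimensions gives
\begin{equation}\label{L4}
   \|\phi\|_{L^4(\Omega)}\le C\|\p\phi\| .
\end{equation}
The trace inequality $\|y(t)\|^2_{L^2}\le2\|y\|\|\p_ty\|$ and the embedding
$H^2(\R^3)\subset L^\infty$ give
\begin{equation}\label{sob}
   \sup|\p^K\phi|\le C\tn{\phi},\qquad[K]\le s-3,
\end{equation}
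first for $K\ne0$, and then for $K=0$ by (\ref{L4}). As $s\ge10$, this covers
the derivatives of $\phi$ in $\rho$ and all derivatives up to third order.
\bigskip

\noindent{\bf Proof of Theorems \ref{glob} and \ref{large}\,:} We proceed in
three steps. The constants $\lambda$ and $\kappa$ may be decreased, in
dependence on $\cK$, $s$, and $\bar\psi$ only.
\smallskip

\underline{Choice of $\psi^*$, $D$, and $f$:} For Theorem \ref{glob} we rescale
to $\eps=1$ and assume at first that $\psi_0-\bar\psi\in H^\infty$. Let $\cK$
be a compact neighborhood of $\bar\psi$. Let $\varphi(t)$ be smooth with
$\varphi(0)=1$ and $\varphi=0$ for $t\ge1$. We take
\[ \psi^*=\bar\psi+\varphi(t)(\psi_0-\bar\psi),\qquad D=\delta,\qquad
   f=-F_1(\psi^*). \]
Then $\|f\|_s$, $\sup|\psi^*-\bar\psi|$, and the $L^2$ and $L^\infty$ norms of
the first sum in $\rho$ are at most $C\|\psi_0-\bar\psi\|_{H^{s+4}}$.

For Theorem \ref{large} let $s=2m$. We extend $\psi^0-\bar\psi$ in $H^\infty$
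to a slightly longer time interval, on which $\psi^0$ still has values in a
compact subset of $\cO$. We reparametrize time by a smooth map from
$[0,\infty[$ into this interval which is the identity on $[0,T]$ and is
eventually constant. This defines $\psi^*$, and $\cK$ is taken to be a compact
neighborhood of the closure of its range. Let $D_1$ be smooth with
$0\le D_1\le1$, $D_1=0$ on $[0,T]$, and $D_1=1$ for $t\ge T_1=T+1$. Now we
replace $\psi^*,\psi^0,D_1$ by their compositions with
$(t,x)\mapsto(t,x)/\Lambda$, and $\eps,T,T_1$ by
$\Lambda\eps,\Lambda T,\Lambda T_1$. This is a symmetry of (\ref{NS}). For
large $\Lambda$, independent of $\eps$, the first sum in $\rho$ is at most
$\kappa/2$. In the new variables we take
\[ D=\delta+D_1,\qquad
   f=\eps(1-D_1)\,\p_\mu\big(B^{\mu\nu}(\psi^*)\p_\nu\psi^*\big). \]
Then $f=-F_\eps(\psi^*)$ on $\Omega_T$, and $\|f\|_s\le C\eps$.

In either case let $N_0$ be the right side of the bound in Lemma \ref{apriori}.
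We may assume $N_0>0$. If the data, respectively $\eps$, are small enough, then
by (\ref{sob}) the condition $\tn{\phi}\le2N_0$ implies all smallness
hypotheses of that lemma.
\smallskip

\underline{Solution for $\delta>0$:} The principal part of (\ref{reg}) is
$-\p_\mu(\cB^{\mu\nu}\p_\nu\phi)$, and
$w_\mu\cdot\cB^{\mu\nu}w_\nu\ge\delta|w|^2$. We use the standard regularity
theory for the Dirichlet problem of such systems \cite{ADN}: if $k\ge5$, the
coefficients lie in $C_b^\infty+H^k$, $z\in H_0^1$, and
$\p_\mu(\cB^{\mu\nu}\p_\nu z)\in H^{l}$ with $0\le l\le k-1$, then
$z\in H^{l+2}$, with the corresponding estimate. By iteration, a solution
$\phi\in H^5$ of (\ref{reg}) lies in $H^\infty$, and each of its Sobolev norms
is bounded in terms of its $H^5$ norm and the given quantities.

Let $\Theta$ be the set of $\vartheta\in[0,1]$ such that (\ref{reg}) with right
side $\vartheta f$ has a solution $\phi\in H^\infty$ with $\tn{\phi}\le N_0$.
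Clearly $0\in\Theta$. By Lemma \ref{apriori} these solutions are bounded in
$H^5$, hence in every $H^k$. So $\Theta$ is closed.

To see that $\Theta$ is open, we linearize at one of these solutions. With
$w=\p\psi$ the linearized operator has the form $\cL'=\cL+D+Q$, where $Q$ is a
matrix with $|Q|\le C\rho$. Let $W=\exp(-\lambda\min(t,T_2))$. For
$z\in C_0^\infty(\Omega)$, Lemma \ref{current} gives
\[ \int_\Omega WSz\cdot\cL'z\ge\int_\Omega W\Big[\tfrac14|Mz|^2
   +\big(c\lambda\,1_{\{t<T_2\}}+\tfrac12D-C\rho\big)|z|^2\Big]. \]
We have $C\rho\le c\lambda$ everywhere. Moreover $C\rho\le D/4$ for $t\ge T_2$
if $T_2$ is suitably chosen. In case (II) take $T_2=T_1$. In case (I) note that
$\rho\to0$ uniformly as $t\to\infty$. Thus the form
$(z,y)\mapsto\langle\cL'z,WSy\rangle$ is coercive on $H_0^1$. Multiplication by
$WS$ is an automorphism of $H_0^1$, so $\cL':H_0^1\to H^{-1}$ is invertible by
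the Lax--Milgram lemma. By regularity, so is
$\cL':H^{s+3}\cap H_0^1\to H^{s+1}$. For nearby $\vartheta$ the implicit
function theorem now provides solutions with $\tn{\phi}\le2N_0$. They are
smooth, and Lemma \ref{apriori} improves the bound to $N_0$. We conclude that
$1\in\Theta$.
\smallskip

\underline{The limit $\delta\to0$:} By (\ref{sob}) the solutions are bounded in
$C_b^3(\bar\Omega)$. A subsequence converges in $C^2$ on compact subsets of
$\bar\Omega$. The limit $\phi$ solves (\ref{reg}) with $\delta=0$ and inherits
the bounds of Lemma \ref{apriori}, (\ref{L4}), and (\ref{sob}).

In case (II) we obtain $F_\eps(\psi^0+\phi)=0$ on $\Omega_T$ and
$\|\phi\|_{H^m}\le C(\tn{\phi}+\|\phi\|)\le C\eps$. Scaling back proves Theorem
\ref{large}.

In case (I) we obtain $F_1(\psi^*+\phi)=0$ on $\Omega$, and (\ref{globest})
follows with the trace inequality. All bounds depend on $\psi_0$ only through
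its $H^{s+4}$ distance from $\bar\psi$. General data are therefore reached by
mollification and the same compactness argument. Finally, for $|K|\le2$ the
function $\p^K\phi$ is uniformly Lipschitz and belongs to $L^2(\Omega)$ or
$L^4(\Omega)$. Hence it tends to zero uniformly as $t\to\infty$. \epf


\section{Comparison of exact and approximate solutions}\label{compsect}

Here we prove Theorem \ref{comp}. Both fields are $C\eps$-slow. For
$z=\tilde\psi^\eps-\psi^\eps$ and small $\eps$, Lemma \ref{diff} therefore
gives
\[ \p_\mu J^\mu+\tfrac\eps4|Lz|^2\le C|z|^2+|F_\eps(\tilde\psi^\eps)|^2,\qquad
   J^0\ge c|z|^2-C\eps^2|Lz|^2 . \]
Fix $\Lambda$ and $\lambda>0$ with $c\Lambda\ge C+1$ and $C\lambda\le\frac14$,
and let $\eps\le\lambda/\Lambda$. Define $W(t)$ by $W(0)=1$ and by letting
$-\dot W/W$ equal $\Lambda$ on $[0,T']$ and $\lambda/\eps$ on $]T',T]$. Then
\[ \p_\mu(WJ^\mu)+W|z|^2\le|F_\eps(\tilde\psi^\eps)|^2 . \]
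We integrate over $\Omega_T$. At $t=0$ we have $J^0=0$. At $t=T$ the integral
of $|J^0|$ is bounded, because $z$ is bounded in $H^2(\Omega_T)$. Since
$W\ge e^{-\Lambda T'}$ on $[0,T']$ and $W(T)\le e^{-\lambda(T-T')/\eps}$, the
theorem follows. \epf


\section{Appendix: Proof of Lemma \ref{apriori}}\label{app}

The time derivatives of $\phi$ at $t=0$ are not known in advance. We recover
them by alternating two estimates, one time derivative after the other.

In case (I) let $W=1$ and $\omega=\delta$. In case (II) let
$W=\exp(-\lambda\min(t,T_1))$ and $\omega=1$. Here $\lambda\le1$ is fixed such
that $C\lambda\le\frac14$ for the constant in (\ref{J0}). In this section
$\int$ denotes the integral over $\Omega$ with weight $W$, and $\oint$ the
integral over $t=0$. We use $\cL$ and $\cJ$ with $w=\p\psi$, so that
$\varrho\le C\rho$. No constant depends on $\kappa,\eps,\delta$, or $T_1$.

Write $\phi_I=\p^I\phi$, let $e_\mu$ be the unit multi-indices, and put
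\begin{align*}
   X^2&=\sum_{[I]\le s-1}|\p\phi_I|^2,&Y^2&=\sum_{[I]\le s}|M\phi_I|^2,\\
   U^2&=\sum_{[I]\le s}|\phi_I|^2,&V^2&=\sum_{[I]\le s-1}|M\phi_I|^2 .
\end{align*}
We sort the terms by the number $r$ of time derivatives,
\begin{align*}
   E_r&=\sum_{[I]\le s,\ I_0=r}\Big(\int\big(|M\phi_I|^2+\omega|\phi_I|^2\big)
   +\oint|\phi_I|^2\Big),\\
   E'_r&=\sum_{[I]\le s-1,\ I_0=r}\Big(\int|\p\phi_I|^2+\oint|M\phi_I|^2\Big),
\end{align*}
with $E_{-1}=E'_{-1}=0$. Let
\begin{gather*}
   \cN^2=\sum_r(E_r+E'_r)=\int(X^2+Y^2+\omega U^2)+\oint(U^2+V^2),\\
   \cE=\kappa\cN^2+\|f\|_s\cN+\|f\|_s^2 .
\end{gather*}
We will show that
\begin{align}
   E_r&\le C(E_{r-1}+E'_{r-1}+\cE),\label{A}\\
   E'_r&\le C(E_r+E'_{r-1}+\cE).\label{B}
\end{align}
By induction on $r$ this gives $\cN^2\le C\cE$. For small $\kappa$ we get
$\cN\le C\|f\|_s$. This is the assertion, apart from the bound on
$\|\phi(t)\|_{L^2}$, which we add at the end.
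\smallskip

\underline{Elementary bounds:} We have $|\phi_I|\le X$ if $1\le[I]\le s$, and
also if $[I]=s+1$ and $I_0\ge1$. From $M^0\p_t=M-M^k\p_k$ it follows that
\begin{align}
   |M^0\p_t\phi_I|&\le Y+CX&&\mbox{if }[I]\le s,\ I_0\ge1,\label{M0a}\\
   |M^0\p_t\phi_I|&\le V+CU&&\mbox{if }[I]\le s-1.\label{M0b}
\end{align}
Furthermore
\begin{equation}\label{low}
   \int\rho\,(|\phi|+X)^2\le C\kappa\cN^2,\qquad
   \int|\phi||f|\le C\cN\|f\|_s .
\end{equation}
This is evident in case (II). In case (I) we use
$\int\rho|\phi|^2\le\|\rho\|\,\|\phi\|_{L^4}^2$ and (\ref{L4}) for the first
bound, and $\|\phi\|_{L^2(\Omega_1)}\le\|\p_t\phi\|$ for the second. Finally,
$\oint|\p^If|^2\le C\|f\|_s^2$ for $[I]\le s-2$ by the trace inequality.
\smallskip

\underline{The differentiated equation:} For $[I]\le s$ we claim that
\begin{gather}
   \cL\phi_I+D\phi_I=\p^If+\sum_{K\le I,\ 1\le[K]\le2}\binom IK
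   (\p^K\cB^{\mu\nu})\,\p_\mu\p_\nu\phi_{I-K}+Z_I,\label{deq}\\
   |Z_I|\le C\rho\Big(|\phi|+|\p\phi|+\sum_{[K]<[I]}|\p\phi_K|\Big).\notag
\end{gather}
Apart from $D\phi$, the left side of (\ref{reg}) is the difference of the
values of
\[ A^\mu\p_\mu\psi-\cB^{\mu\nu}\p_\mu\p_\nu\psi
   -d\cB^{\mu\nu}[\p_\mu\psi]\,\p_\nu\psi \]
at $\psi$ and at $\psi^*$. The claim for $I=0$ follows at once. For $I\ne0$ we
apply the product and chain rules, and split each differentiated factor
according to $\psi=\psi^*+\phi$. The terms with $\p\phi_I$, and those in which
the factor $\p_\mu\p_\nu\psi$ has become $\p_\mu\p_\nu\phi_{I-K}$ with
$[K]\le2$, are displayed in (\ref{deq}). The terms without a derivative of
$\phi$ combine to $O(\rho|\phi|)$. Every other term has at least two
differentiated factors, of total weight at most $s+4$, and its $\phi$-factors
have the form $\p\phi_K$ with $[K]<[I]$. At most one factor can have weight
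above $s/2+2$. So all factors but the heaviest $\phi$-factor are bounded by
$\rho$. The commutator with $D$ obeys the same bound, and the claim is proved.

In particular $|Z_I|\le C\rho(|\phi|+X)$, and $|Z_I|\le C\kappa U$ if
$[I]\le s-2$. To treat the sum in (\ref{deq}) we need the following lemma.

\begin{lemma}\label{negl}
Let $Q$ be a matrix function with $|Q|+|\p Q|\le C\kappa$. For fixed $k,l$ each
of the following integrals is $O(\kappa\cN^2)$:
\begin{align*}
   &{\rm(a)}\ \int Q\,\p_k\phi_I\cdot M\p_t\phi_I,&&[I]\le s-1,\\
   &{\rm(b)}\ \int Q\,\p_k\p_l\phi_I\cdot\p_t^2\phi_I,&&[I]\le s-2,\\
   &{\rm(c)}\ \int(\p_kM^0)\,\p_t^2\phi_I\cdot M^0\p_k\p_t\phi_I,&&[I]\le s-2,\\
   &{\rm(d)}\ \oint Q\,\phi_K\cdot M^0\phi_I,&&[K]\le s+1,\ [I]\le s.
\end{align*}
\end{lemma}
\pf Integration of $\p_t(WQ\p_ky\cdot z)-\p_k(WQ\p_ty\cdot z)$ over $\Omega$
shows that
\begin{multline}\label{swap}
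   \Big|\int Q\p_ky\cdot\p_tz\Big|\le\int|Q||\p_ty||\p_kz|
   +\oint|Q||\p_ky||z|\\
   +C\int\big(|\p Q|+|Q||\dot W|/W\big)|\p y||z| .
\end{multline}

For (a) take $y=\phi_I$ and $z=M\phi_I$. Then
$\p_\mu z=M\p_\mu\phi_I+O(\kappa X)$, and (\ref{swap}) gives the bound
$C\kappa\int X(X+Y)+C\kappa\oint UV$.

For (b) take $y=\p_l\phi_I$ and $z=\p_t\phi_I$. The bound is
$C\kappa\int X^2+C\kappa\oint U^2$.

For (c) take $z=\p_t\phi_I$, $y=M^0z$, and $Q=(\p_kM^0)\tr$. The integrand
equals
\[ Q\p_ky\cdot\p_tz-Q\tr z\cdot Q\tr\p_tz
   =Q\p_ky\cdot\p_tz-\tfrac12\p_t|Q\tr z|^2+O(\kappa X^2). \]
Here $|z|+|\nabla z|\le CX$ and $|z|\le U$. Also $|\p y|\le C(X+Y)$ by
(\ref{M0a}), and $|\p_ky|\le C(U+V)$ by (\ref{M0b}). We apply (\ref{swap}) to
the first term and integrate the second.

For (d) only $[K]=s+1$ needs an argument. We may assume $I_0\ge1$, since
otherwise $\phi_I=0$ at $t=0$. As $s+1$ is odd, $K$ contains a spatial
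derivative $\p_l$. We move it to the other factor. Then $|\phi_{K-e_l}|\le U$,
and $|M^0\p_l\phi_I|\le V+CU$ by (\ref{M0b}). \epf

\underline{Proof of (\ref{A}), interior terms:} Let $z=\phi_I$ with $[I]\le s$
and $I_0=r$. We integrate (\ref{gard}). In case (II) the weight produces the
term $\lambda\cJ^0(z)$ for $t<T_1$, to which we apply (\ref{J0}). With
$DSz\cdot z\ge\frac12D|z|^2$ and (\ref{low}) we find in both cases
\begin{equation}\label{en}
   c\int\big(|Mz|^2+\omega|z|^2\big)-\oint\cJ^0(z)
   \le\int Sz\cdot(\cL z+Dz)+C\kappa\cN^2 .
\end{equation}
We claim that the right side is at most $C\cE$. By (\ref{low}) this holds for
the contributions of $\p^If$ and $Z_I$ in (\ref{deq}). Consider a term of the
sum, and put $y=\phi_{I-K}$.

Let $K=e_k+e_l$. Then $|\p_\mu\p_\nu y|\le X$ unless $\mu=\nu=0$, and the term
with $\mu=\nu=0$ is of type (a) or (b) in Lemma \ref{negl}, namely (b).

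Let $K=e_\sigma$, so that $z=\p_\sigma y$. Then
\[ Sz\cdot(\p_\sigma\cB^{\mu\nu})\p_\mu\p_\nu y
   =(\p_\sigma M^\mu)Sz\cdot M\p_\mu y
   +S''M^\mu z\cdot(\p_\sigma M^\nu)\p_\mu\p_\nu y . \]
In the first term $|M\p_\mu y|\le Y$, except possibly when $\mu=0$ and
$\sigma\ne0$, and then the term is of type (a). In the second term we integrate
by parts with respect to $x^\mu$. Since
$\p_\mu(S''M^\mu z)=S''Mz+O(\kappa X)$, the interior part is bounded by
$C\kappa\int X(X+Y)$. The boundary part is of type (d). This proves the claim.
\smallskip

\underline{Proof of (\ref{A}), boundary term:} If $r=0$, then $\cJ^0(z)=0$ at
$t=0$ and we are done. If $r\ge1$, write $z=\p_ty$ with $y=\phi_{I'}$ and
$[I']\le s-2$. Then
\[ \cL y=A^0z-\cB^{0\nu}\p_\nu z+A^k\p_ky-(M^k)\tr M\p_ky+O(\kappa U). \]
In (\ref{deq}) for $I'$, all terms of the sum are $O(\kappa U)$ except those
with $K=e_k$ and $\mu=\nu=0$. Hence
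\begin{multline*}
   \cB^{0\nu}\p_\nu z=A^0z-\sum_kI'_k\,(\p_k\cB^{00})\,\p_t^2\phi_{I'-e_k}\\
   +O\big(|y|+|\nabla y|+|M\nabla y|+|\p^{I'}f|+\kappa U\big).
\end{multline*}
We insert this into
$-\cJ^0(z)=-\frac12z\cdot\tilde A^0z+Sz\cdot\cB^{0\nu}\p_\nu z$. The terms
quadratic in $z$ add up to $+\frac12z\cdot A^0z+O(\kappa U^2)$, which has the
favorable sign. The sum over $k$ produces
\[ (\p_kM^0)Sz\cdot M^0\p_t^2\phi_{I'-e_k}
   +S''M^0z\cdot(\p_kM^0)\p_t^2\phi_{I'-e_k}. \]
The first term is $O(\kappa U(U+V))$ by (\ref{M0b}), and the second is of type
(d). Since $y$ contains $r-1$ time derivatives, we arrive at
\[ -\oint\cJ^0(z)\ge c\oint|z|^2-C(E_{r-1}+E'_{r-1}+\cE). \]
Together with (\ref{en}) this is (\ref{A}).
\smallskip

\underline{Proof of (\ref{B}):} Let $y=\phi_I$ with $[I]\le s-1$ and $I_0=r$.
We multiply (\ref{deq}) by
\[ v=(A^0)^{-1}A^\mu\p_\mu y=\p_ty+H^k\p_ky,\qquad H^k=(A^0)^{-1}A^k . \]
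On the right side of (\ref{deq}), all terms of the sum are $O(\kappa X)$ except
for $(\p_k\cB^{00})\p_t^2\phi_{I-e_k}$. The product of this term with
$H^l\p_ly$ is of type (b). Its product with $\p_ty=\p_k\p_t\phi_{I-e_k}$ is the
sum of a term of type (c) and of
$(\p_kM^0)\p_ty\cdot M^0\p_t^2\phi_{I-e_k}$, which is $O(\kappa X(X+Y))$ by
(\ref{M0a}). Therefore
\begin{equation}\label{rel0}
   \int v\cdot(\cL y+Dy)\le C\cE .
\end{equation}

On the left side we have $\int D^2|y|^2\le CE_r$ and
\[ v\cdot\cL y=v\cdot A^0v-v\cdot\p_\mu\big((M^\mu)\tr My\big)+O(\kappa X^2). \]
For the part $\p_ty$ of $v$ we use the Rellich identity
\[ -\p_ty\cdot\p_\mu\big((M^\mu)\tr My\big)
   =\tfrac12\p_t|My|^2-\p_\mu(M^\mu\p_ty\cdot My)+O(\kappa X^2). \]
After integration its boundary term is
\[ \oint\big(M^0\p_ty\cdot My-\tfrac12|My|^2\big)
   =\oint\big(\tfrac12|My|^2-M^k\p_ky\cdot My\big), \]
which again has the favorable sign. The part $H^k\p_ky$ of $v$ contributes
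$-M^\mu H^k\p_ky\cdot\p_\mu(My)+O(\kappa X^2)$. For $\mu\ne0$ this is bounded
by $C|\nabla y||M\nabla y|+C\kappa X^2$. For $\mu=0$ we apply (\ref{swap}),
which requires no smallness, with $z=My$ and $Q=M^0H^k$. Now $|Q|\le C$ and
$|\p Q|\le C\kappa$.

In these integrations $\dot W$ occurs only in case (II). It multiplies terms
bounded by $C(|My|^2+|\p y||My|)$. Since
$\oint|\nabla y|^2+\int(|My|^2+|M\nabla y|^2)\le CE_r$, we obtain from
(\ref{rel0})
\begin{equation}\label{rel}
   \int|v|^2+\oint|My|^2\le
   C\Big(E_r+E_r^{1/2}\Big(\int|\p y|^2\Big)^{1/2}+\cE\Big).
\end{equation}
Thus (\ref{B}) follows once we know that
\begin{equation}\label{full}
   \int|\p y|^2\le C\Big(\int|v|^2+E_r+E'_{r-1}\Big).
\end{equation}
Note that $|\p y|\le C(|v|+|\nabla y|)$. In case (II) we have
$\int|\nabla y|^2\le E_r$. In case (I) with $r\ge1$ we have
$\p_ky=\p_t\phi_{I-e_0+e_k}$, so that $\int|\nabla y|^2\le E'_{r-1}$.

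There remains case (I) with $r=0$. Then $y$ vanishes at $t=0$, and its
extension by zero lies in $H^1(\R^4)$. By Lemma \ref{pos}(ii), homogeneity, and
Plancherel's theorem,
\begin{align*}
   \|\p y\|&\le C\big(\|A^\mu(\bar\psi)\p_\mu y\|
   +\|L^\mu(\bar\psi)\p_\mu y\|\big)\\
   &\le C\big(\|v\|+\|My\|+\kappa\|\p y\|\big).
\end{align*}
For small $\kappa$ this gives (\ref{full}), and (\ref{B}) is proved.
\smallskip

\underline{The $L^2$ bound in case (I):} We integrate (\ref{gard}) with
$z=\phi$ over $\Omega_t$, and use (\ref{deq}) for $I=0$ together with
(\ref{low}). The integral of $\cJ^0(\phi)$ over $\R^3$ at time $t$ is then at
most $C\cE$. By (\ref{J0}) and the trace inequality,
\[ \|\phi(t)\|_{L^2}^2\le C\big(\|\p\phi(t)\|_{L^2}^2+\cE\big)
   \le C(\cN^2+\cE)\le C\|f\|_s^2 . \]
Lemma \ref{apriori} is now established. \epf


\end{document}
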